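\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{corr}{Corollary}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diam}{diam}

\title{The adsorption transition of self-avoiding walks\\
on the square lattice is continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study self-avoiding walks on the square lattice which are attracted to an
impenetrable line, and prove that their adsorption transition is continuous:
the density of visits to the line tends to zero at the critical point. The
proof rests on a planar inequality which compares the numbers of folded and
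unfolded bridges up to logarithmic factors. From it we derive a bound on the
free energy of weakly pulled walks, and a lower bound on the weight of large
excursions from the surface. The two bounds together exclude a jump in the
density of visits. For adsorbing walks subject to a force, it follows that
both discontinuities across the first order desorption line vanish at the
point where this line meets the free phase.
\end{abstract}

\section{Introduction}

A long polymer near an attractive wall is free at high temperature and bound
to the wall at low temperature \cite{DeBell}. For random walks and directed
walks the transition can be analysed completely, because successive excursions
from the wall are independent. It is of first order exactly when an excursion
has finite mean length at the critical point \cite{Fisher,Giacomin}. For
self-avoiding walks the existence of the transition was proved in 1982 by
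Hammersley, Torrie and Whittington \cite{HTW}. Janse van Rensburg and
Whittington \cite{JW} added a pulling force and showed that there are exactly
three phases: free, adsorbed and ballistic. The transition from the adsorbed
to the ballistic phase is of first order \cite{GJW}. The transition from the
free to the ballistic phase occurs at zero force \cite{Beaton,IV}, and it is
continuous by the sub-ballisticity theorem of Duminil-Copin and Hammond
\cite{DCH}.

The order of the third transition, adsorption itself, is recorded as an open
problem in \cite{JW}. Simulations indicate a continuous transition, with
crossover exponent $1/2$ in two dimensions \cite{BOP}. On the honeycomb
lattice an exact identity locates the critical point \cite{BBDDG}, but no such
identity is known for the square lattice. Continuity is not a formal
consequence of the definitions. Some models of prudent walks adsorb through a
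first order transition \cite{BI}, and in models of DNA denaturation the
avoidance between a loop and the rest of the chain is believed to make the
transition first order \cite{KMP}. That avoidance is the main difficulty here.

In this paper we prove that the transition on the square lattice is
continuous (Theorem~\ref{main}). If it were not, there would be a critical
adsorbed walk lying in a very flat region along the surface. We construct a
family of large excursions which stay clear of this region, and show that its
total weight is too large for such a walk to exist. The construction needs
estimates on critical bridges which lose only logarithmic factors at each
scale. These come from the inequality for folded bridges in
Section~\ref{sec:fold}. It also needs a much stronger form of sub-ballisticity
than those in \cite{DCH,APPP}, which we prove in Section~\ref{sec:pull}.

Several of our tools are taken from earlier work. We use unfolding \cite{HW},
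irreducible bridges \cite{Kesten}, their exponentially tilted laws
\cite{CC,IV}, and the zigzags of \cite{DCH}. Lu \cite{Lu} recently used the
planar order of the two branches at a fold to offset part of the cost of
unfolding. Our inequality serves a similar purpose, but has a different proof.
Joining two walks by the Cauchy--Schwarz inequality goes back to
\cite{Hammersley}, and we control the multiplicity of a join by counting
renewal points, as in \cite{KP}.

\section{Free energies and bridges}\label{sec:def}

Vertices of $\mathbb Z^2$ have coordinates $(x_1,x_2)$. A \emph{walk}
$\omega=(\omega_0,\dots,\omega_n)$ is a self-avoiding nearest neighbour path,
translated to start at the origin unless we place it elsewhere. We write
$|\omega|=n$ for its length, $\omega[i,j]$ for a subwalk, and $\diam\omega$
for the larger of its spans in the two coordinate directions. Concatenation is
written as a product. The growth constant is $\mu$, and there are at least
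$\mu^n$ walks of length $n$. For a set $\mathcal A$ of walks put
\[
\|\mathcal A\|=\sum_{\omega\in\mathcal A}\mu^{-|\omega|}.
\]
Positive constants $c$ and $C$ may change from line to line.

A walk is \emph{positive} if it lies in $x_2\ge0$. Its \emph{visits} are its
vertices, other than the first, on the surface $x_2=0$, and $v(\omega)$ is
their number. A \emph{loop} is a positive walk which ends on the surface, and
an \emph{excursion} is a loop with exactly one visit. Every loop is a
concatenation of excursions. A loop of length $n$ is \emph{unfolded} if
$0<x_1(\omega_i)\le x_1(\omega_n)$ for $1\le i\le n$. Let $C_n(a)$ be the sum
of $a^{v(\omega)}$ over positive walks of length $n$. The following facts are
from \cite{HTW}; see also \cite{JW}.

\begin{lemm}\label{lem:HTW}
The limit $\kappa(a)=\lim_n n^{-1}\log C_n(a)$ exists and is a convex function
of $\log a$. It is unchanged if the sum is restricted to loops or to unfolded
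loops. There is an $a_c\in(1,\infty)$ such that $\kappa(a)=\log\mu$ for
$a\le a_c$ and $\kappa(a)>\log\mu$ for $a>a_c$.
\end{lemm}

The densities of visits $\cE_-(a)\le\cE_+(a)$ are the left and right
derivatives of $\kappa$ with respect to $\log a$. Our main result, proved in
Section~\ref{sec:order}, is the following.

\begin{theo}\label{main}
On the square lattice $\cE_+(a_c)=0$. Equivalently, $\kappa$ is differentiable
at $a_c$, and $\cE_\pm(a)\to0$ as $a\downarrow a_c$.
\end{theo}

We need bridges in two directions. A \emph{frame} is one of the two coordinate
systems
\[
(z,w)=(x_2,\,x_1)\quad\text{(axial)},\qquad
(z,w)=(x_1+x_2,\;x_2-x_1)\quad\text{(diagonal)}.
\]
We call $z$ the \emph{level}, and draw $z$ upwards and $w$ to the right. In
either frame a step changes $z$ by at most one, and the signed permutations of
$(z,w)$ are symmetries of the lattice. A walk $\beta$ of length $n\ge0$ is a
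\emph{bridge} if $0<z(\beta_i)\le z(\beta_n)$ for $1\le i\le n$. Its
\emph{height} is $H(\beta)=z(\beta_n)$ and its \emph{offset} is
$\Delta(\beta)=w(\beta_n)$. A non-empty bridge is \emph{irreducible} if it is
not a product of two non-empty bridges. Each bridge factors uniquely into
irreducible ones. A \emph{segment} of a bridge is a product of consecutive
factors, possibly none. Unfolded loops factor uniquely into irreducible
unfolded loops in the same way.

\begin{lemm}\label{lem:concat}
Let $u\ge0$ be a weight on bridges, or on unfolded loops, with
$u(\alpha\beta)\ge u(\alpha)u(\beta)$. Let size mean either length or, for
bridges, height.

\emph{(i)} If the objects of size $n$ have total weight at most $e^{o(n)}$,
then the irreducible objects have total weight at most $1$.

\emph{(ii)} If $u$ is multiplicative and the irreducible objects have total
weight at most $1$, then so do the objects of any one size.
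\end{lemm}

\begin{proof}
If (i) failed, a finite set of irreducible objects would have weight greater
than $1$, and its products would give exponential growth. In (ii) the total
weight is the probability that a possibly killed renewal process hits the
given size.
\end{proof}

For a force $f\in\mathbb R^2$ write $f\cdot\omega=f\cdot(\omega_n-\omega_0)$.
By submultiplicativity the limit
\[
\psi(f)=\lim_{n\to\infty}\frac1n\log\sum_{|\omega|=n}\mu^{-n}e^{f\cdot\omega}
\]
exists. It is convex and invariant under the lattice symmetries, and
$0=\psi(0)\le\psi(f)\le|f|$. For $s>0$ we abbreviate $\psi((0,s))$ to
$\psi(s)$. In a given frame we write $f\cdot x=\sigma z+\tau w$. Define
$\psi_N(f)$ to be the value of $t$ for which
\[
\sum_{\gamma\text{ irreducible bridge},\ |\gamma|\le N}
\mu^{-|\gamma|}e^{f\cdot\gamma-t|\gamma|}=1 .
\]
This is a smooth convex function of $f$. Finally, for a loop put
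$W(\omega)=\mu^{-|\omega|}a_c^{v(\omega)}$.

\begin{lemm}\label{lem:basic}
The following hold in either frame.

\emph{(i)} Let $t\ge\psi(f)$ and give a bridge $\beta$ the weight
$\mu^{-|\beta|}e^{f\cdot\beta-t|\beta|}$. The irreducible bridges, the bridges
of any one length, and the bridges of any one height each have total weight at
most $1$. The unfolded loops of any one length have total $W$-weight at most
$1$.

\emph{(ii)} If $\sigma\ge0$ then $\psi_N(f)\uparrow\psi(f)$ as $N\to\infty$.

\emph{(iii)} For $n\ge1$ and $0<s\le1$,
\[
\sum_{|\omega|=n}\mu^{-n}e^{s\diam\omega}\le e^{n\psi(s)+C\sqrt n},\qquad
\sum_{\omega\text{ loop},\ |\omega|=n}W(\omega)\le e^{C\sqrt n}.
\]

\emph{(iv)} For small $f$ we have $\psi(f)\ge c|f|^3$.
\end{lemm}

\begin{proof}
Part (i) follows from Lemmas~\ref{lem:HTW} and~\ref{lem:concat}.

For the other parts recall the decomposition in \cite{HW}. Cut a walk of
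length $n$ at its last lowest vertex, reverse the first part, and put an
upward step in front of it. Cutting each part at successive last extremes of
$z$, and reflecting, gives two lists of bridges, each with strictly decreasing
heights. These determine the walk, and one of the heights is at least the
$z$-span of the walk. Change the sign of $w$ in the first list and concatenate
all the bridges. This map is at most $e^{C\sqrt n}$ to one. Its image is a
bridge of length $n+1$, with height at least the $z$-span of the walk and
offset within $1$ of that of the walk. Thus for $\sigma\ge0$ bridges have free
energy $\psi(f)$, which gives (ii) by (i) and Lemma~\ref{lem:concat}(ii). The
same map gives the first bound in (iii). For the second, unfold a loop by
reflections in vertical lines and add a first step along the surface, as in
\cite{HTW}. This is again at most $e^{C\sqrt n}$ to one, and it changes $W$ by
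a constant factor.

For (iv) use the axial frame and let $t=\psi(s)$. By (i) the sum of
$\mu^{-|\beta|}e^{-t|\beta|}$ over bridges of height $h$ is at most $e^{-sh}$.
If $S(\omega)$ is the vertical span, the decomposition gives
\[
\sum_\omega\mu^{-|\omega|}e^{-t|\omega|+sS(\omega)/2}
\le C\prod_{h\ge1}(1+e^{-sh/2})^2\le Ce^{4/s}.
\]
At least $\mu^n/2$ walks of length $n$ have $S\ge\sqrt n-1$. Taking
$n=\lceil400s^{-4}\rceil$ gives $tn\ge6/s-C$, so $\psi(s)\ge cs^3$. By
symmetry and convexity $\psi(f)\ge\psi(\max\{|f_1|,|f_2|\})$.
\end{proof}

\section{Folded bridges}\label{sec:fold}

Fix a frame. For a lattice path $\omega$, let $\omega^i$ be the path obtained
by reflecting the part after time $i$ in the line $z=z(\omega_i)$. This
reverses the $z$-increments after time $i$ and leaves the $w$-increments
alone, so these operations are commuting involutions.

A pair $(\alpha,\beta)$ of non-empty bridges is a \emph{hairpin} if the folded
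path $\xi=(\alpha\beta)^{|\alpha|}$ is self-avoiding and each endpoint of
$\xi$ has an \emph{escape curve}. By this we mean a simple polygonal curve
from the endpoint to infinity which has no other point on $\xi$ and never
rises above the level of that endpoint. The path $\xi$ determines the pair,
since $|\alpha|$ is the last time at which its level is maximal. A pair of
bridges in which at least one is empty also counts as a hairpin.

One bridge may be foldable at many of its renewal points, so the map
$(\alpha,\beta)\mapsto\alpha\beta$ can be far from injective. But a bridge
which can be folded at either of two points can also be folded at both, and
the result is another bridge. We now make this precise.

Fix a length $n$, an offset $\Delta$, and positive integers $h_1,h_2$. Let
$\cV$ be the set of folded paths with this length and offset which come from
hairpins such that
\[
h_1\le H(\alpha)<2h_1,\qquad h_2\le H(\beta)<2h_2,
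\]
and such that the last step of $\alpha$ increases $w$. Let $\cI$ be the set of
bridges with length $n$, offset $\Delta$ and height less than $2h_1+2h_2$. A
time $i$ is a \emph{pivot} of $\omega\in\cI$ if $\omega^i\in\cV$ and the step
into $\omega_i$ increases $w$. A pivot $i$ is \emph{early} if $\omega[0,i]$ is
a bridge of height at least $h_1$. It is \emph{late} if $\omega[i,n]$ is a
bridge of height at least $h_2$. A pivot may be both.

\begin{lemm}\label{lem:switch}
Let $i$ be an early pivot and $j\ge i$ a late pivot of $\omega\in\cI$. Then
$\omega'=(\omega^i)^j$ belongs to $\cI$, with $i$ as an early pivot and $j$ as
a late pivot.
\end{lemm}

\begin{proof}
We may assume $i<j$. We have $(\omega')^i=\omega^j$ and
$(\omega')^j=\omega^i$, and $\omega'$ has the same steps as $\omega$ before
time $i$ and after time $j$. It is therefore enough to show that
$\omega'\in\cI$.

Let $z_k$ and $z'_k$ be the levels of $\omega_k$ and $\omega'_k$, and let
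$h=z_n-z_j\ge h_2$. For $i\le k\le j$ the number $z_k$ is a level of
$\omega^j\in\cV$. Hence $z_k<2h_1\le2z_i$ and $z'_k=2z_i-z_k>0$. For $k\le j$
the number $z'_k$ is a level of $\omega^i\in\cV$, whose last level is
$z'_j-h$. Hence
\[
z'_k<2h_1,\qquad z'_k<z'_j-h+2h_2\le z'_j+h=z'_n .
\]
The case $k=j$ gives $h<2h_2$. So $\omega'$ satisfies the inequalities
defining a bridge, and $z'_n<2h_1+2h_2$.

It remains to prove self-avoidance. The paths $\omega'[0,j]$ and
$\omega'[i,n]$ are congruent to parts of $\omega^i$ and $\omega^j$. We need
only show that the vertices of $\omega'$ before time $i$ differ from those
after time $j$. If $z_j\le z_i$ then $z'_j\ge z'_i$, and these two sets of
vertices occupy different levels.

Suppose that $z_j>z_i$. Let $\alpha^*$ be the reflection of $\omega[0,i]$ in
the level $z_i$, and let $\gamma^*$ be the reflection of $\omega[j,n]$ in the
level $z_j$. The reflection of the whole of $\omega'$ in the level $z_i$
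consists of $\alpha^*$, $\omega[i,j]$ and $\gamma^*$. Let $\Gamma_-$ be an
escape curve for the first point of $\omega^j$. Let $\Gamma_+$ be the
reflection in the level $z_i$ of an escape curve for the last point of
$\omega^i$. Then $\Gamma_-$ lies in $z\le0$ and avoids $\gamma^*$. The curve
$\Gamma_+$ lies in $z\ge z_n$, avoids $\alpha^*$, and meets $\omega$ only at
$\omega_n$. Thus $\Gamma=\Gamma_-\cup\omega\cup\Gamma_+$, oriented like
$\omega$, is a simple curve which divides the plane into an open left side and
an open right side.

The curve $\gamma^*\setminus\{\omega_j\}$ avoids $\Gamma$, because $\omega^j$
is self-avoiding and the curve lies below the level $z_j$. At $\omega_j$ the
walk $\omega$ arrives from the left and leaves upwards. It does not leave to
the left, since then $\omega$ or $\omega^j$ would retrace a step. The
reflected step therefore leaves on the right side of $\Gamma$, and all of
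$\gamma^*\setminus\{\omega_j\}$ lies on that side.

Now delete the last half edge of $\alpha^*$ and raise the rest by a small
$\epsilon>0$. The resulting curve lies above the level $z_i$, and it avoids
$\omega[i,n]\cup\Gamma_+$, so it avoids $\Gamma$. In the axial frame it ends
just above an edge of $\omega$ directed to the right. In the diagonal frame
$\omega$ arrives at $\omega_i$ from the lower left and leaves to the right,
while the last edge of $\alpha^*$ lies to the upper left. In both cases the
raised curve is on the left side of $\Gamma$. Hence the vertices of $\alpha^*$
lie in the closure of the left side, and they miss
$\gamma^*\setminus\{\omega_j\}$.
\end{proof}

\begin{lemm}\label{lem:count}
$|\cV|\le\bigl(4\lceil\log_2(n+1)\rceil+1\bigr)\,|\cI|$.
\end{lemm}

\begin{proof}
Let $T$ be the set of triples $(\omega,i,j)$ as in Lemma~\ref{lem:switch}. By
that lemma $(\omega,i,j)\mapsto(\omega',i,j)$ is an involution of $T$. For a
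mass function $\nu\ge0$ on $T$, extended by zero outside $T$, define the
\emph{loads}
\[
A(\omega,i)=\sum_j\nu(\omega,i,j),\qquad B(\omega,j)=\sum_i\nu(\omega,i,j).
\]
Call $\nu$ \emph{$\epsilon$-admissible} if every load is at most $\epsilon$
and
\begin{equation}\label{eq:adm}
\sum_iA(\xi^i,i)\le1,\qquad\sum_jB(\xi^j,j)\le1
\qquad\text{for every }\xi\in\cV .
\end{equation}
Putting unit mass on $(\alpha\beta,|\alpha|,|\alpha|)$, for each hairpin
counted by $\cV$, gives a $1$-admissible function of total mass $|\cV|$. We
claim that an $\epsilon$-admissible function can be replaced by an
$\epsilon/2$-admissible one with a loss of at most $4|\cI|$ in total mass.
This proves the lemma, since after $\lceil\log_2(n+1)\rceil$ replacements each
$\omega$ carries mass at most $1$.

Fix $\omega$ and let $M$ be the mass it carries. Define non-decreasing right
continuous step functions $i(u)$ and $j(u)$ on $[0,M)$ which take the values
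$i$ and $j$ on intervals of lengths $A(\omega,i)$ and $B(\omega,j)$. Since
$\nu$ is supported on $i\le j$, we have $i(u)\le j(u)$. With
$I_k=[2k,2k+2)$, set
\[
\nu_1(\omega,i,j)=\frac12\sum_{k=0}^{\lfloor M/2\rfloor-2}
\bigl|\{u\in I_k:i(u)=i\}\bigr|\;\bigl|\{u\in I_{k+1}:j(u)=j\}\bigr| .
\]
This is supported on $T$ and gives $\omega$ mass at least $M-4$. Its loads do
not exceed those of $\nu$, and
$\nu_1(\omega,i,j)\le\frac12A(\omega,i)B(\omega,j)$.

Let $\nu_2$ be the image of $\nu_1$ under the involution, with loads $A_2$ and
$B_2$. For $\xi\in\cV$ the involution exchanges $(\xi^i,i,j)$ and
$(\xi^j,i,j)$. Hence
\[
A_2(\xi^i,i)=\sum_j\nu_1(\xi^j,i,j)\le\frac\epsilon2\sum_jB(\xi^j,j)
\le\frac\epsilon2,\qquad
\sum_iA_2(\xi^i,i)\le\sum_jB(\xi^j,j)\le1 .
\]
Every non-zero value of $A_2$ is of this form. The same argument applies to
$B_2$, using the first inequality in \eqref{eq:adm}. This proves the claim.
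\end{proof}

\begin{theo}\label{thm:fold}
For $n\ge0$, $d\ge1$ and any $\Delta$, the number of hairpins with total
length $n$, total offset $\Delta$ and both heights at most $d$ is at most
$C\log^3(n+2)$ times the number of bridges with length $n$, offset $\Delta$
and height at most $4d$.
\end{theo}

\begin{proof}
Each bridge accounts for at most two hairpins with an empty member. In any
other hairpin the last step of $\alpha$ changes $w$, since otherwise the
folded path would retrace it. Classify these hairpins by the sign of that
change and by the powers of two $h_1,h_2\le\min\{d,n\}$ which bound their
heights as above. Apply Lemma~\ref{lem:count}, or its mirror image, to each
class.
\end{proof}

\section{The free energy of pulled walks}\label{sec:pull}

In this section we fix a frame and a small force $f\ne0$ with
$0\le\tau\le\sigma/2$, and write $L=\log(1/|f|)$. We take $N\ge|f|^{-4}$ so
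large that $t=\psi_N(f)\ge\frac34\psi(f)$. Constants do not depend on $f$ or
$N$. For a bridge $\beta$ put
\[
Q(\beta)=\mu^{-|\beta|}e^{\sigma H(\beta)+\tau\Delta(\beta)-t|\beta|}
\]
if all its factors have length at most $N$, and $Q(\beta)=0$ otherwise. On
irreducible bridges $Q$ is a probability law, and $\P$ and $\E$ refer to this
law. Let $m(d)=\E\min\{H,d\}$. For $d\ge1$,
\begin{equation}\label{eq:renewal}
\sum_\beta Q(\beta)e^{-H(\beta)/d}=\frac1{1-\E e^{-H/d}}\le\frac{2d}{m(d)} .
\end{equation}

\subsection{Bounds on zigzags}

Let $V(d)$ be the sum of $Q(\alpha)Q(\beta)$ over hairpins with both heights
at most $d$.

\begin{lemm}\label{lem:V}
If $1\le d\le1/\sigma$ then $V(d)\le CL^3d/m(d)$.
\end{lemm}

\begin{proof}
A hairpin with length $n$ and offset $\Delta$ contributes at most
$e^2\mu^{-n}e^{\tau\Delta-tn}$. By Theorem~\ref{thm:fold} and
\eqref{eq:renewal}, those with $n\le|f|^{-4}$ contribute at most
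$CL^3\sum_{H(\beta)\le4d}Q(\beta)\le CL^3d/m(d)$. Since $\tau\le\sigma/2$,
symmetry and convexity show that the force $x\mapsto\tau w$ has free energy at
most $\psi(f)/2$. By Lemma~\ref{lem:basic}(i) and (iv), the remaining hairpins
contribute at most
\[
e^2\sum_{n>|f|^{-4}}(n+1)e^{-n\psi(f)/4}\le1\le d/m(d).\qedhere
\]
\end{proof}

Let $\omega$ be a bridge of length $n$, with levels $z_k$. A \emph{zigzag} of
$\omega$ is a pair of times $p<q$ such that $\alpha=\omega[0,p]$, the
reflection $\beta$ of $\omega[p,q]$ under $z\mapsto-z$, and
$\gamma=\omega[q,n]$ are all bridges. Its \emph{depth} is $D=z_p-z_q$, and it
\emph{covers} the $D$ levels $z_q\le\ell<z_p$. We use four properties.

\medskip
(Z1) Distinct zigzags occupy disjoint time intervals, the part of $\omega$
between two of them is a bridge, and their top levels $z_p$ are non-decreasing
in time. A zigzag of a factor of $\omega$ is a zigzag of $\omega$. These
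statements follow directly from the definition.

(Z2) If $\omega$ is irreducible, every level $1\le\ell<H(\omega)$ is covered.
Indeed, let $k$ be the last time with $z_k\le\ell$. Let $p$ be the last time
at which $z$ is maximal on $[0,k]$. Irreducibility gives $z_p>\ell$. Now take
$q$ to be the last time at which $z$ is minimal on $[p,n]$.

(Z3) If $\omega$ is irreducible, then $H(\alpha)>D$, and deleting the first
factor of $\alpha$ leaves a height at most $D$. Similarly $H(\gamma)\ge D$,
and deleting the last factor of $\gamma$ leaves a height less than $D$.
Otherwise the deleted factor would be a factor of $\omega$.

(Z4) A final segment of $\alpha$ of height at most $D$ forms a hairpin with
any initial segment of $\beta$. For one escape curve, follow $\omega$ back to
$\omega_0$ and then go straight down. For the other, follow $\omega$ on to
$\omega_q$ and then go straight down. In the same way, any final segment of
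$\beta$ forms a hairpin with an initial segment of $\gamma$ of height at most
$D$.

\begin{lemm}\label{lem:zig}
Let $d\le1/\sigma$ be a power of two. For an irreducible bridge with law $Q$
the following hold.

\emph{(i)} The expected total depth of the zigzags of depth less than $d$ is
at most $CL^7m(d)$.

\emph{(ii)} $\E H\le CL^7\,\E[He^{-\sigma H}]$.

\emph{(iii)} For $h\ge2d$, the expected number of levels in $[h,H-h]$ covered
by zigzags of depth less than $d$ is at most $CL^6(d/h)^2(\E H)^2/m(d)$.
\end{lemm}

\begin{proof}
A bridge $\omega$ with a marked zigzag is determined by
$(\alpha,\beta,\gamma)$, and
\begin{equation}\label{eq:three}
Q(\omega)\le Q(\alpha)Q(\beta)Q(\gamma)e^{-2\sigma D},\qquad D=H(\beta).
\end{equation}
Divide the depths into $O(L)$ classes indexed by the powers of two
$r\le1/\sigma$. The class $r$ is $[r,2r)$, except that the last class is
$[r,\infty)$. In the class $r$ we have $e^{-2\sigma D}\le e^2e^{-D/r}$. Let
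$Z_r$ be the expected total depth of the zigzags in this class.

Let $\gamma_1,\gamma_2,\dots$ be independent with law $Q$. Let $\phi(\beta)$
be the probability that every product $\gamma_k\cdots\gamma_1$ of height less
than $r$ forms a hairpin with every initial segment of $\beta$. By (Z3), for
fixed $\beta$ the possible $\alpha$ are values of this product at the first
time its height exceeds $D$. By (Z4) their total weight is at most
$\phi(\beta)$. Likewise the possible $\gamma$ have total weight at most
$\phi'(\beta)$, which is defined using final segments of $\beta$ and the
products $\gamma_1\cdots\gamma_k$. Passing to an initial segment can only
increase $\phi$, and passing to a final segment can only increase $\phi'$.
Write $D$ as the sum of the heights of the factors of $\beta$, and split
$\beta$ at the selected factor. This gives
\[
Z_r\le e^2\,S\,S'\,\E[He^{-H/r}],\qquad
S=\sum_\beta Q(\beta)e^{-H(\beta)/r}\phi(\beta),
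\]
where $S'$ is defined in the same way from $\phi'$.

To bound $S$, choose $\ell$ uniformly from $\{1,\dots,r\}$ and let
$\widehat\alpha$ be the longest product $\gamma_k\cdots\gamma_1$ of height
less than $\ell$. The probability that $\widehat\alpha=\alpha_0$ is
\[
\frac{Q(\alpha_0)}r\sum_{\ell=H(\alpha_0)+1}^{r}
\P\bigl(H\ge\ell-H(\alpha_0)\bigr)\le Q(\alpha_0)\frac{m(r)}r .
\]
So the terms of $S$ with $H(\beta)<r$ contribute at most $V(r)m(r)/r$. In the
other terms, cut $\beta$ after its shortest initial segment $\beta_0$ of
height at least $r$. By \eqref{eq:renewal} the sum over the remainder is at
most $2r/m(r)$. The segment $\beta_0$ is a stopped product of independent
factors, so the same random cutting can be applied to it. This gives
$\sum Q(\beta_0)\phi(\beta_0)\le V(r)(m(r)/r)^2$. By Lemma~\ref{lem:V} we
obtain $S\le3V(r)m(r)/r\le CL^3$. The same bound holds for $S'$. Hence
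\[
Z_r\le CL^6\,\E[He^{-H/r}]\le CL^6\min\bigl\{m(r),\,\E[He^{-\sigma H}]\bigr\}.
\]
Summing over $r<d$ proves (i). By (Z2), $\E H\le1+\sum_rZ_r$. A bridge with
one step shows that $\E[He^{-\sigma H}]\ge c$, and (ii) follows.

In (iii) both $\alpha$ and $\gamma$ have height at least $h$. By (Z3) the
first factor of $\alpha$ and the last factor of $\gamma$ have height at least
$h/2$, and what remains of each has height at most $D$. Split $\beta$ at a
factor as before, and use \eqref{eq:three} and (Z4). The expectation is at
most $\P(H\ge h/2)^2\,V(d)^2\,m(d)$. Markov's inequality and
Lemma~\ref{lem:V} complete the proof.
\end{proof}

\subsection{Bounds on $\psi(s)$}

If $\psi$ were nearly linear over a long range of forces, the pulled walk
would have few deep zigzags. Lemma~\ref{lem:zig} then forces most of its
height to come from small factors, and these can be reflected almost freely.
Its velocity would have to be almost parallel to the $z$-axis of both frames,
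which is impossible.

\begin{lemm}\label{lem:gain}
Let $\delta=1/200$. If $f$ is small and $0<2f_1\le f_2\le3f_1$, then
\[
\psi(L^{10}f)\ge(1+\delta)L^{10}\psi(f).
\]
\end{lemm}

\begin{proof}
By continuity we may assume that $\psi$ is differentiable at $f$. Put
$u=\nabla\psi(f)$. In both frames $0\le\tau\le\sigma/2$. Convexity and the
symmetry exchanging $z$ and $w$ give $w(u)\le z(u)$. Also
$f\cdot u\ge\psi(f)>0$, so $z(u)>0$. Suppose that the stated inequality fails.
We show that
\begin{equation}\label{eq:drift}
w(u)\le z(u)/4
\end{equation}
in each frame. This says that $u_1\le u_2/4$ and $u_1\ge3u_2/5$, which is a
contradiction since $u_2>0$.

Fix a frame. Write $f_0=L^{10}f$, with components $\sigma_0$ and $\tau_0$, and
put $t_0=\psi(f_0)$. For every bridge let
$Q_0(\beta)=\mu^{-|\beta|}e^{f_0\cdot\beta-t_0|\beta|}$. By
Lemma~\ref{lem:basic}(ii) and convexity, $\nabla\psi_N(f)\to u$. This gradient
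is the mean displacement of an irreducible bridge $\gamma$ with law $Q$,
divided by $\E|\gamma|$. Since $t_0<(1+\delta)f_0\cdot u$, for large $N$ we
have
\[
t_0\,\E|\gamma|\le(1+\delta)\E[f_0\cdot\gamma],\qquad
\E[f\cdot\gamma]\le2\sigma\E H .
\]
Suppose that a function $F$ on irreducible bridges satisfies
$\sum Q_0e^F\le1+\delta\sigma_0$. Jensen's inequality and $\E H\ge1$ then give
\begin{equation}\label{eq:jensen}
\E F\le\delta\sigma_0+\E\log\frac Q{Q_0}
\le\delta\sigma_0+(1+\delta L^{10})\,\E[f\cdot\gamma]
\le4\delta\sigma_0\,\E H .
\end{equation}
We use this three times. Let $d$ be the power of two in
$[2L^2/\sigma_0,4L^2/\sigma_0)$ and let $h=\lceil L^7d\rceil$. Then
$\sigma h\le C/L$.

First, let $Y$ be the total depth of the zigzags of depth at least $d$. Cut a
bridge of height $n$ at the ends of these zigzags. By (Z1) we get bridges and
reflected bridges, whose heights are determined by a non-decreasing sequence
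of top levels in $[1,n]$ and by the depths. Bridges of a given height have
$Q_0$-weight at most $1$, and reflection multiplies the weight of a bridge of
height $D$ by $e^{-2\sigma_0D}$. Hence
\[
\sum_{H(\omega)=n}Q_0(\omega)e^{\sigma_0Y(\omega)}
\le\Bigl(1-\sum_{D\ge d}e^{-\sigma_0D}\Bigr)^{-n}\le e^{\delta\sigma_0n}.
\]
By (Z1) and Lemma~\ref{lem:concat}(i) we may take
$F=\sigma_0Y-\delta\sigma_0H$ in \eqref{eq:jensen}. Thus
$\E Y\le5\delta\E H$. By (Z2) and Lemma~\ref{lem:zig}(i) it follows that
$\E H\le CL^7m(d)$. If $H\ge4h$, there are at least $H/2$ levels in $[h,H-h]$.
So Lemma~\ref{lem:zig}(iii) gives
\begin{equation}\label{eq:tall}
\E[H;H\ge4h]\le(10\delta+C/L)\,\E H .
\end{equation}

Second, take $F=\bigl(\frac12\sigma_0(|\Delta|-H)-L^2\bigr)_+$. When $F>0$ we
have
\[
f_0\cdot\gamma+F\le\tau_0H+\sigma_0|\Delta|-L^2 .
\]
The forces $x\mapsto\tau_0z\pm\sigma_0w$ are images of $f_0$ under lattice
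symmetries. Lemma~\ref{lem:basic}(i) therefore gives
$\sum Q_0e^F\le1+2e^{-L^2}$, and \eqref{eq:jensen} gives
$\E(|\Delta|-H-d)_+\le8\delta\E H$. If $|\Delta|>10h$ then
$|\Delta|\le2(|\Delta|-H-d)_++2H\mathbf 1_{\{H\ge4h\}}$. With
\eqref{eq:tall} this shows that
\begin{equation}\label{eq:wide}
\E\bigl[|\Delta|;|\Delta|>10h\bigr]\le(36\delta+C/L)\,\E H .
\end{equation}

Third, the forces $x\mapsto\pm\sigma_0w$ have free energy at most $t_0$. We
may therefore take $F=\log\cosh(\sigma_0\Delta)-f_0\cdot\gamma$, which gives
$\E\log\cosh(\sigma_0\Delta)\le3\sigma_0\E H$. Since $\sigma_0h\ge1$, we have
$\Delta^2\le C(h/\sigma_0)\log\cosh(\sigma_0\Delta)$ when $|\Delta|\le10h$.
Pair each irreducible bridge with its image under $w\mapsto-w$. We find
\[
\E[\Delta;|\Delta|\le10h]=\E[\Delta\tanh(\tau\Delta);|\Delta|\le10h]
\le C\tau h\,\E H\le(C/L)\,\E H .
\]
Together with \eqref{eq:wide} this gives $\E\Delta\le\E H/4$ when $f$ is
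small. Letting $N\to\infty$ proves \eqref{eq:drift}.
\end{proof}

\begin{theo}\label{thm:sub}
For small $s>0$,
\[
\psi(s)\le s\exp\Bigl(-\frac{c\log(1/s)}{\log\log(1/s)}\Bigr).
\]
\end{theo}

\begin{proof}
We have $\psi(s)\le\psi(f)$ for $f=(s/2,s)$. Starting from this force,
Lemma~\ref{lem:gain} can be applied at least $c\log(1/s)/\log\log(1/s)$ times
before the force exceeds $\sqrt s$. Each application multiplies $\psi(f)/|f|$
by at least $1+\delta$, and this ratio never exceeds $1$.
\end{proof}

\subsection{Bridges of a prescribed size}

From now on we use the axial frame. For small $s$ let $L=\log(1/s)$. Call a
bridge \emph{$s$-confined} if its length is at most $L^2/\psi(s)$ and its
diameter is at most $2L^2/s$.

\begin{lemm}\label{lem:blocks}
For small $s$ the following hold.

\emph{(i)} The sum of $\mu^{-|\beta|}e^{-3\psi(s)|\beta|/4}$ over the bridges
which are not $s$-confined is at most $e^{-L^2/2}$.

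\emph{(ii)} There is a set $\mathcal B(s)$ of $s$-confined bridges, all with
the same number of factors and all of height at least $1/(sL^8)$, such that
$\|\mathcal B(s)\|\ge L^{-10}$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lem:basic}(i), the bridges which are too long contribute at most
$Ce^{-3L^2/4}/\psi(s)$. Given a bridge of length $n$, choose a leftmost and a
rightmost vertex. Reflect the part before the earlier of them, and the part
after the later, in the vertical lines through those vertices. The result is a
bridge with $|\Delta|$ at least the original horizontal span, and the map is
at most $(n+1)^2$ to one. Apply Lemma~\ref{lem:basic}(i) with the forces
$(0,s)$ and $(\pm s,0)$. The sum of $\mu^{-n}$ over bridges of length $n$ and
diameter at least $r$ is at most $3(n+1)^2e^{n\psi(s)-sr}$. Take $r=2L^2/s$,
sum over $n\le L^2/\psi(s)$, and use $\psi(s)\ge cs^3$. This proves (i).

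For (ii) take $f=(0,s)$ and $k=\lceil1/(s\E H)\rceil$. Let $S$ be the height
of a product of $k$ independent irreducible bridges with law $Q$. By Jensen's
inequality $(\E e^{-sH})^{k-1}\ge e^{-1}$. Hence Lemma~\ref{lem:zig}(ii) gives
\[
\E[Se^{-sS}]=k\,\E[He^{-sH}]\,(\E e^{-sH})^{k-1}\ge\frac c{sL^7}.
\]
The values $S<1/(sL^8)$ and $S>L^2/s$ contribute $o(1/(sL^7))$. Therefore
\[
\E\bigl[e^{-sS};\ 1/(sL^8)\le S\le L^2/s\bigr]\ge cL^{-9}.
\]
The left side is a sum of $\mu^{-|\beta|}e^{-t|\beta|}$ over bridges with
exactly $k$ factors. By (i) we may discard those which are not $s$-confined.
\end{proof}

\section{The order of the transition and the phase diagram}\label{sec:order}

For a loop $\omega$ and $M\ge1$, call an excursion of $\omega$ \emph{long} if
its length exceeds $M$. Let $X_M(\omega)$ be the sum of the diameters of the
long excursions.

\begin{lemm}\label{lem:LD}
For $0<s\le1$ and $n\ge1$,
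\[
\sum_{\omega\text{ loop},\ |\omega|=n}W(\omega)e^{sX_M(\omega)}
\le\exp\bigl(n\psi(s)+Cn/\sqrt M+C\sqrt n\bigr).
\]
\end{lemm}

\begin{proof}
Cut the loop at the ends of its long excursions, and label each piece
according to whether it is one of them. There are $r\le2n/M+1$ non-empty
pieces. Their lengths satisfy
$\sum_i\sqrt{\ell_i}\le\sqrt{rn}\le2n/\sqrt M+\sqrt n$. By
Lemma~\ref{lem:basic}(iii), the sum over a piece of length $\ell$ with a given
label is at most $e^{\ell\psi(s)+C\sqrt\ell}$. By increasing $C$ we gain a
factor $e^{-C'\sqrt\ell}$ for each piece, where
$2\sum_{\ell\ge1}e^{-C'\sqrt\ell}\le1/2$. These factors pay for the sum over
$r$, the lengths and the labels.
\end{proof}

\subsection{Consequences of a jump}

Until the end of the proof of Theorem~\ref{main} we assume that
\begin{equation}\label{eq:jump}
\rho=\cE_+(a_c)>0 ,
\end{equation}
and we allow constants to depend on $\rho$. Put
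$\varepsilon(h)=\exp(-(\log h)^{3/4})$. Let $N_h(\omega)$ be the number of
excursions of a loop $\omega$ which reach height $h$.

\begin{lemm}\label{lem:pi}
The restriction of $W$ to irreducible unfolded loops is a probability law
$\pi$ with finite mean length. For integers $h\ge1$ it satisfies
$\E_\pi N_h\le C\varepsilon(h)/h$.
\end{lemm}

\begin{proof}
For $\theta>0$, convexity gives $\kappa(a_ce^\theta)\ge\log\mu+\rho\theta$.
Thus the sum of $We^{\theta v}$ over unfolded loops of length $n$ is at least
$e^{\rho\theta n-o(n)}$. Those with $v<\rho n/2$ contribute at most
$e^{\rho\theta n/2}$. The others therefore have $W$-weight at least
$e^{-\theta n}$ for large $n$. Since $\theta$ is arbitrary, their $W$-weight
is $e^{o(n)}$.

By Theorem~\ref{thm:sub} we can fix $s$, and then an integer $M\ge8/\rho$,
with $\psi(s)+C/\sqrt M\le\rho s/16$. By Lemma~\ref{lem:LD} the loops with
$X_M>\rho n/8$ have exponentially small weight. So the unfolded loops with
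$v\ge\rho n/2$ and $X_M\le\rho n/8$ have weight $e^{o(n)}$.

The visits of an unfolded loop occur in order from left to right. Otherwise
two disjoint subwalks in the half-plane would have interlacing endpoints on
the surface. Call a visit \emph{exposed} if its column meets no long
excursion. Each of the loops just selected has at least
$\rho n/2-X_M-n/M\ge\rho n/4$ exposed visits.

Let $0<t<\rho/8$, and cut such a loop at any $k=\lfloor tn\rfloor$ of its
exposed visits. A piece running from column $b$ to column $b'$ lies in
$b-M\le x_1\le b'+M$, and it meets the surface only in $[b,b']$. Adding $M+1$
steps along the surface at each end makes it an unfolded loop. The $k+1$ loops
obtained determine the original loop and the cuts. So, if $G(t)$ is the sum of
$W(\omega)e^{-t|\omega|}$ over all unfolded loops,
\[
G(t)^{k+1}\ge\binom{\lceil\rho n/4\rceil}{k}c^{k+1}e^{-tn+o(n)},
\]
with $c$ independent of $t$. Taking $k$th roots gives $G(t)\ge c/t$. On the
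other hand $G(t)$ is finite by Lemma~\ref{lem:basic}(i). By unique
factorisation,
\[
0<1-\sum_{\gamma\text{ irreducible}}W(\gamma)e^{-t|\gamma|}=\frac1{G(t)}\le Ct .
\]
Letting $t\downarrow0$ shows that $\pi$ is a probability law with finite mean
length.

Now let $M\ge1$ and $0<s\le1$ be arbitrary. Since $X_M$ is additive under
concatenation, Lemmas~\ref{lem:LD} and~\ref{lem:concat}(i) give
\[
\E_\pi\exp\bigl(sX_M-(\psi(s)+C/\sqrt M)|\gamma|\bigr)\le1 .
\]
Take $s=M^{-1/4}$. Jensen's inequality and Theorem~\ref{thm:sub} give
$\E_\pi X_M\le C(\psi(s)/s+s)\le C\varepsilon(M)$. Finally $hN_h\le X_h$.
\end{proof}

Let $g(r)=r\exp(-(\log r)^{2/3})$, which is increasing for $r\ge2$, and let
\[
R=\{(-r,x_2):\ r\ge1,\ 0\le x_2\le g(r+1)\}.
\]
Call an excursion from the origin to $(b,0)$, with $b\ge1$, \emph{clear} if it
avoids $R$ and the image of $R$ under $x_1\mapsto b-x_1$.

\begin{lemm}\label{lem:insert}
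The set $\mathcal A_h$ of clear excursions which reach height $h$ satisfies
$\|\mathcal A_h\|\le C\varepsilon(h)/h$.
\end{lemm}

\begin{proof}
Let $\gamma_j$ and $\gamma'_j$, for $j\ge1$, be independent with law $\pi$.
Consider the event that $\gamma_1$ and $\gamma'_1$ are single steps, and that
$\gamma_j$ and $\gamma'_j$ stay at height at most $g(j)$ for every $j\ge2$.
For large $j$, Lemma~\ref{lem:pi} bounds the probability that $\gamma_j$ is
too high by $C\varepsilon(g(j))/g(j)$, and this is summable. A single step
satisfies every one of the conditions. So the event has positive probability
$c$.

Let $\eta\in\mathcal A_h$. On this event the path
$\cdots\gamma_2\gamma_1\,\eta\,\gamma'_1\gamma'_2\cdots$ is self-avoiding,
since the vertices before $\eta$ lie in $R$ and those after $\eta$ lie in its
image. Call a vertex on the surface a junction if no earlier vertex is to its
right and every later vertex is strictly to its right. Every junction is an
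endpoint of some $\gamma_j$ or $\gamma'_j$, because these are irreducible, and
all sufficiently distant endpoints are junctions. The two nearest junctions
around $\eta$ bound an irreducible unfolded loop. A union bound gives
\[
c\le\sum W(\omega)W(\omega'),
\]
where the sum is over unfolded loops $\omega$ and $\omega'$, possibly empty,
for which $\omega\eta\omega'$ is an irreducible unfolded loop. Multiply by
$W(\eta)=a_c\mu^{-|\eta|}$ and sum over $\eta\in\mathcal A_h$. Each
irreducible unfolded loop occurs at most $N_h$ times. Hence
$c\|\mathcal A_h\|\le\E_\pi N_h$.
\end{proof}

A \emph{foot} is a non-empty walk from the origin which lies in $x_2>0$ after
time zero and ends at one of its rightmost vertices. It is \emph{clear} if it
avoids $R$. A \emph{cut} of a walk is a line $x_1=k+\frac12$, with $k$ an
integer, which the walk crosses exactly once.

\begin{lemm}\label{lem:feet}
\emph{(i)} The set $\mathcal F$ of feet of length at most $n$ has
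$\|\mathcal F\|\le Cn^2$.

\emph{(ii)} For $K,h\ge1$, the set $\mathcal F$ of clear feet which have at
most $K$ cuts and end at height at least $h$ has
$\|\mathcal F\|\le C\sqrt K\,\varepsilon(h)^{1/3}$.
\end{lemm}

\begin{proof}
Take two feet which end at the same height. Follow the first, make one step to
the right, and then follow backwards the reflection of the second in a
vertical line. The result is an excursion, and the added step crosses a cut.
The two feet can be recovered from the excursion and this cut.

An excursion which leaves the surface splits, at its last highest vertex, into
a bridge and a reflected bridge. So those of length at most $2n+1$ have total
weight at most $(2n+1)^2$. In (i) there are at most $n$ final heights and at
most $2n+1$ choices of the cut. The Cauchy--Schwarz inequality gives
$\|\mathcal F\|^2\le\mu n(2n+1)^3$.

In (ii) the excursion is clear and has at most $2K+1$ cuts. Let $\mathcal F_r$
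consist of the feet in $\mathcal F$ whose final height is in $[r,2r)$, where
$r$ is an integer. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:insert},
\[
\|\mathcal F_r\|^2\le\mu r(2K+1)\|\mathcal A_r\|\le CK\varepsilon(r).
\]
Take square roots and sum over $r=2^i\lceil h\rceil$ with $i\ge0$.
\end{proof}

\subsection{Continuity of the transition}

\begin{proof}[Proof of Theorem~\ref{main}]
We construct a set of bridges which contradicts Lemma~\ref{lem:feet}. Put
\[
s_j=e^{-j^2},\qquad h_j=j^{-16}e^{j^2},\qquad r_j=2j^4e^{j^2}.
\]
By Lemma~\ref{lem:blocks}, for large $j$ the bridges in $\mathcal B(s_j)$ have
height at least $h_j$ and diameter at most $r_j$, and
$\|\mathcal B(s_j)\|\ge j^{-20}$. Fix $j_0$ so large that this holds for
$j\ge j_0$ and that
\begin{equation}\label{eq:clear}
g\bigl((2j+1)r_j+1\bigr)<h_{j-1}\qquad\text{for }j\ge j_0 .
\end{equation}
This is possible because the logarithms of the two sides are
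$j^2-j^{4/3}+O(\log j)$ and $j^2-O(j)$. Let $\iota$ be the straight vertical
bridge of height $\lceil h_{j_0-1}\rceil$.

Let $J$ be large. Put $t=\psi(s_J)$ and
\[
B=\sum_{\beta\text{ bridge}}\mu^{-|\beta|}e^{-t|\beta|},\qquad 1\le B\le2/t .
\]
Let $\cG$ be the set of products
\[
\iota\,\beta_{j_0}\cdots\beta_J\;\beta\;\beta'_J\cdots\beta'_{j_0}\,\iota ,
\]
where $\beta_j,\beta'_j\in\mathcal B(s_j)$ and $\beta$ is any $s_J$-confined
bridge. Every block except $\beta$ has a prescribed number of factors, so the
product determines its blocks. By Lemma~\ref{lem:blocks}(i) the choices of
$\beta$ have total weight at least $B/2$. Hence
\begin{equation}\label{eq:lower}
\|\cG\|\ge Be^{-CJ\log J}.
\end{equation}
The bridges in $\cG$ have length less than $n=\lfloor3J^5/t\rfloor$. By
Lemma~\ref{lem:basic}(iv), both $n$ and $B$ are at most $e^{4J^2}$.

Each bridge in $\cG$ avoids $R$. Indeed, a vertex of $\beta_j$ has
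$x_2\ge h_{j-1}$ and $|x_1|\le jr_j$. A vertex after $\beta_J$ has
$x_2\ge h_{J-1}$ and $|x_1|\le(2J+1)r_J$. In both cases \eqref{eq:clear}
applies. The same estimates hold when the bridge is read downwards from its
last vertex.

Add a final upward step to the bridge, and cut it at the first interior vertex
with maximal $x_1$. The first part is a clear foot. So is the second part,
after it is reversed and reflected in a horizontal line. The two feet
determine the bridge, and at least one of them ends at height at least $h_J$.

Put $K=J^6B$. A foot with $k\ge1$ cuts consists of a shorter foot followed by
a bridge in the $x_1$-direction with $k$ factors. The sum of
$\mu^{-|\gamma|}e^{-t|\gamma|}$ over irreducible bridges is $1-1/B$. So the
sum of $\mu^{-|\beta|}$ over bridges with length at most $n$ and more than $K$
factors is at most $e^{tn}Be^{-K/B}$. By Lemma~\ref{lem:feet}(i), the members
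of $\cG$ in which one of the feet has more than $K$ cuts contribute at most
\[
Cn^4B\,e^{3J^5-J^6}\le e^{-J^5}
\]
to $\|\c­G\|$ when $J$ is large. We bound the other members by
Lemma~\ref{lem:feet}(ii), with $h=h_J$ for one foot and $h=1$ for the other.
This gives
\[
\|\cG\|\le CK\varepsilon(h_J)^{1/3}+e^{-J^5}\le B\exp(-J^{3/2}/4)
\]
for large $J$, which contradicts \eqref{eq:lower}. Hence \eqref{eq:jump} is
false. The equivalent statements follow from convexity.
\end{proof}

We return to the model with a force. Give a positive walk the weight $a^vy^h$,
where $h$ is the height of its last vertex. It is shown in \cite{JW} that the
free energy is $\kappa(a,y)=\max\{\kappa(a),\lambda(y)\}$, where $\lambda$ is
the free energy of pulled walks which do not interact with the surface. We
have $\lambda(y)=\log\mu$ exactly when $y\le1$ \cite{Beaton}. For $a>a_c$ the
boundary $y=y_c(a)$ between the adsorbed and ballistic phases is given by
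$\lambda(y)=\kappa(a)$.

\begin{corr}
\emph{(i)} At $a=a_c$ with no force, and for each $\epsilon>0$, the
probability that a positive walk of length $n$ has more than $\epsilon n$
visits decays exponentially in $n$.

\emph{(ii)} The free energy $\kappa(a,y)$ is differentiable at $(a_c,1)$,
where the three phases meet. The jumps across $y=y_c(a)$ in the density of
visits and in the scaled height of the endpoint both tend to zero as
$a\downarrow a_c$.
\end{corr}

\begin{proof}
The probability in (i) is at most
$e^{-\theta\epsilon n}C_n(a_ce^\theta)/C_n(a_c)$, and
$\kappa(a_ce^\theta)-\kappa(a_c)=o(\theta)$ by Theorem~\ref{main}. For (ii),
Theorem~\ref{thm:sub} gives $\lambda(e^s)-\log\mu\le\psi(s)=o(s)$. So both
terms in the maximum equal $\log\mu$ and have derivative zero at $(a_c,1)$.
The two jumps are one-sided logarithmic derivatives of $\kappa$ at $a$ and of
$\lambda$ at $y_c(a)$. Since $y_c(a)\to1$, they tend to zero by convexity.
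\end{proof}

\section{Discussion}

We have shown that self-avoiding walks on the square lattice adsorb
continuously. With \cite{DCH,GJW}, this decides for each of the three phase
boundaries in \cite{JW} whether the transition is of first order on this
lattice. The two boundaries of the free phase are continuous. Desorption by a
force is of first order, with jumps that vanish at zero force. The proof uses
neither the value of $\mu$ nor that of $a_c$.

Two questions remain open. The argument is by contradiction and gives no rate,
so it does not approach the predicted behaviour
$\kappa(a)-\log\mu\asymp(a-a_c)^2$. It also does not treat the cubic lattice.
We used planarity in Lemma~\ref{lem:switch}. We used it again to order the
visits along the surface, so that a positive density of visits forces the
adsorbed walk to be ballistic. In three dimensions the adsorbed walk is not
expected to be ballistic, and a different way of inserting large excursions
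would be needed.

\end{document}
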